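\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cross}{\operatorname{cr}}
\newcommand{\CC}{\mathcal C}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{A fixed-parameter Pfaffian algorithm for\\
min-sum disjoint paths in planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $k$ vertex-disjoint paths of minimum total length, joining
prescribed pairs of vertices in an undirected $n$-vertex planar graph, can be
found deterministically in time $2^{O(k^2)}n^{O(1)}$. The terminals may be
anywhere, and the result extends to polynomially bounded edge weights and to
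orientable surfaces. The optimum is read off from derivatives of a Pfaffian
with respect to the monodromies of a connection.
\end{abstract}

\section{Introduction}

Panova and Wilson \cite{PW}, building on work of Kenyon and Wilson \cite{KW},
counted the spanning forests of certain annular graphs that join the boundary
nodes in a prescribed pairing. One puts a connection with monodromy $z$ on the
graph, so that paths remember how they wind, and inverts a linear system to
separate the pairings. The inverse is singular at $z=1$, and what survives in
the limit $z\to1$ is a combination of Pfaffians involving derivatives in $z$.
However often the paths wind, the number of Pfaffians is bounded in terms of
the number of nodes. We use this idea to prove that the min-sum disjoint paths
problem is fixed-parameter tractable on planar graphs.

Let $G$ be an undirected graph with $n$ vertices, nonnegative edge weights $w$,
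and $2k$ distinct \textbf{terminals} $s_1,t_1,\dots,s_k,t_k$. A
\textbf{linkage} is a set of $k$ vertex-disjoint paths, the $i$th of which
joins $s_i$ to $t_i$. The \textbf{min-sum disjoint paths problem} asks for a
\textbf{shortest linkage}, that is, one of minimum total weight.

The existence of a linkage can be decided in time $f(k)n^{O(1)}$ \cite{RS13}.
For planar graphs one can take $f(k)=2^{O(k^2)}$ \cite{LMPSZ}; see \cite{COW}
for recent work on surfaces. Much less is known about shortest linkages.
Bj\"orklund and Husfeldt \cite{BH} gave a randomized polynomial-time algorithm
for $k=2$. For planar graphs there are algorithms for various arrangements of
the terminals on one or two faces \cite{CS,KS,BNZ,DIKM,CD}, and there is a
fixed-parameter algorithm for the grid \cite{MMPS}. Pilipczuk, Stamoulis, and
W{\l}odarczyk \cite{PSW} gave a fixed-parameter algorithm for the more special
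planar problem in which each path must be a shortest path between its ends.
They list as open whether the min-sum problem has a polynomial-time algorithm
even for three paths in a planar graph. On general graphs the problem is
W[1]-hard \cite{Lo}, so a fixed-parameter algorithm is not expected there.

\subsection{Shortest linkages in terms of Pfaffians}

\begin{theorem}\label{main}
Suppose $G$ is given with an embedding in a closed orientable surface $S$ of
genus $g$, and its edge weights lie in $\{0,1,\dots,W\}$, where $W\geq1$. A
deterministic algorithm finds a shortest linkage, or reports that there is no
linkage, in time
\[
2^{O((k+g)^2)}\,(nW)^{O(1)}\,.
\]
In particular, for unweighted planar graphs the time is $2^{O(k^2)}n^{O(1)}$.
\end{theorem}

We may assume that $k\geq2$, and we write $\kappa=k+g$. Replacing $w$ by $nw+1$
makes the weights positive, and a shortest linkage for the new weights is
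shortest for the old ones. We then add edges to make the embedding cellular,
and take two barycentric subdivisions. Each piece of an original edge gets the
weight of that edge, and every other edge gets a weight exceeding the total
weight of these pieces. A shortest linkage uses such a heavy edge only if the
original graph has no linkage. So in the proof of Theorem~\ref{main} we assume
that \emph{$G$ is a simplicial triangulation of $S$ with positive integer
weights}. We measure its size by the total weight $N=(\kappa nW)^{O(1)}$.

Let $\Sigma$ be $S$ with a small open disk removed around each terminal. A
\textbf{pants decomposition} $\CC$ consists of the $2k$ boundary curves of
$\Sigma$, together with $3g-3+2k$ disjoint simple closed curves that cut
$\Sigma$ into \textbf{pairs of pants} (spheres with three holes). The curves
avoid the vertices of $G$ and cross its edges transversally. For an edge or a
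subgraph $H$, we let $\cross(H)$ be its total number of crossings with $\CC$.
Theorem~\ref{main} combines the following two statements.

\begin{theorem}\label{list}
In time $2^{O(\kappa)}N^{O(1)}$ one can compute an integer
$D=2^{O(\kappa)}\log N$ and a list of pants decompositions, such that each
shortest linkage $L$ has $\cross(L)\leq D$ for some decomposition in the list.
\end{theorem}

\begin{theorem}\label{extract}
Given a pants decomposition and an integer $D\geq\kappa$, one can find a
linkage of minimum weight among those with $\cross(L)\leq D$, or report that
there is none, in time $D^{O(\kappa)}(N+\cross(G))^{O(1)}$.
\end{theorem}

A linkage with few crossings may still spiral many times along each curve of
$\CC$, so there can be too many isotopy classes to list. The Pfaffian sums over
all the spirals at once.

Several ingredients come from earlier work. The use of $\SL$-connections to
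distinguish systems of disjoint curves is due to Fock and Goncharov \cite{FG}
and, for lattice models, to Kenyon \cite{Ke}. Our connection is a standard one
in eigenvalue and twist coordinates (see \cite{Ka}), and the leading-term
computation in Lemma~\ref{weights} is in the manner of Charles and March\'e
\cite{CM}. Datta et al.\ \cite{DIKM} used winding numbers modulo $k$ for
terminals on two faces. The proof of Theorem~\ref{list} uses region growing
\cite{LR}, a Bers-type construction of short curves (see \cite{Bu}), and the
``round or cut'' strategy \cite{CFLP}, carried out by the relaxation method
\cite{MS}.

\subsection{Example}

Take $k=2$ on the sphere, and suppose that the one non-boundary curve $C$
separates $s_1,s_2$ from $t_1,t_2$. Two disjoint paths that each cross $C$ once
make some number $\tau$ of half-turns along $C$, and the parity of $\tau$
decides whether they form a linkage. Let $a_\tau$ be the generating function of
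such configurations, and for $\rho=0,1$ let
$P_\rho(u)=\sum_q a_{2q+\rho}u^q$.

Our Pfaffian has two variables $z$ and $b$ attached to $C$. If $C$ may be
crossed at most twice, and we ignore winding at the terminals, the coefficient
of $b^2$ is
\[
\pm P_0(z^2)\pm zP_1(z^2)\,.
\]
Its values at $z=\pm1$ give the totals $P_0(1)$ and $P_1(1)$ for the two
pairings, without giving the individual $a_\tau$'s. If four crossings are
allowed, the coefficient of $b^4$ has a factor that vanishes at $z=1$, so
derivatives are needed. The four-crossing configurations also contribute to the
coefficient of $b^2$ and must be subtracted from it, which leads to a
triangular system.

\subsection{Corollaries}

For weights written in binary we obtain an approximation scheme.

\begin{corollary}
For arbitrary nonnegative integer weights and $0<\varepsilon<1$, a linkage of
weight at most $1+\varepsilon$ times the minimum can be found, if a linkage
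exists, in time $2^{O((k+g)^2)}$ times a polynomial in $1/\varepsilon$ and the
input length.
\end{corollary}

\begin{proof}
Try each possibility for the largest edge weight $w_0$ in a shortest linkage,
and delete all heavier edges. If $w_0>0$, replace $w(e)$ by
$\lceil nw(e)/(\varepsilon w_0)\rceil$. Apply Theorem~\ref{main}. A linkage has
fewer than $n$ edges, so the rounding error is at most $\varepsilon w_0$.
\end{proof}

The algorithm of \cite{PSW} needs a planar graph and positive weights. For
polynomially bounded weights both conditions can be relaxed, at the cost of a
larger dependence on $k$.

\begin{corollary}
Under the hypotheses and within the time bound of Theorem~\ref{main}, one can
decide whether there is a linkage in which every path is a shortest path
between its ends.
\end{corollary}

\begin{proof}
Compare the weight of a shortest linkage with the sum of the $k$ distances.
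\end{proof}

\section{Irrelevant vertices and standard multicurves}

We recall two known theorems. The first is the irrelevant vertex theorem of
Robertson and Seymour \cite{RS7}; see also \cite{GHR}. The single-exponential
bound is due to Adler et al.\ \cite{AKK} for the sphere, and to Mazoit
\cite{Ma} for general surfaces.

\begin{theorem}\label{irrelevant}
There is an explicit $K=2^{O(k+g)}$ with the following property. Let $H$ be a
graph embedded in $S$ that has a linkage. Suppose that $K$ disjoint cycles
$O_1,\dots,O_K$ of $H$ bound closed disks
$\Delta_1\subset\dots\subset\Delta_K$, and that $\Delta_K$ contains no
terminal. If $v$ is a vertex in the interior of $\Delta_1$, then $H-v$ has a
linkage.
\end{theorem}

Deleting $v$ can make the shortest linkage longer, so we do not use the theorem
to simplify the graph. We use it to obtain an inequality.

\begin{lemma}\label{disk}
Let $O_1,\dots,O_K$ be cycles of $G$ as in Theorem~\ref{irrelevant}, and let
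$E'$ be a set of edges whose ends lie in the interior of $\Delta_1$. Every
shortest linkage $L$ satisfies $w(L\cap E')\leq\sum_j w(O_j)$.
\end{lemma}

\begin{proof}
Start with $H=L\cup O_1\cup\dots\cup O_K$, and delete the vertices in the
interior of $\Delta_1$ one at a time. By Theorem~\ref{irrelevant} the remaining
graph has a linkage $L'$. Hence
$w(L)\leq w(L')\leq w(L)-w(L\cap E')+\sum_j w(O_j)$.
\end{proof}

The second theorem concerns curves. Fix a pants decomposition $\CC$, and mark a
point on each of its curves, away from $G$. The three boundary circles of a
pair of pants are its \textbf{cuffs}, so each non-boundary curve of $\CC$ has
two cuffs. We orient each cuff so that its pair of pants lies on the left. In
each pair of pants we draw a \textbf{tripod}, a tree with three legs ending at
the marked points of the cuffs. Its complement is a disk. The tripods can be
drawn in polynomial time, and it does not matter how often a linkage crosses
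them.

A \textbf{multicurve} is a disjoint union of simple closed curves and arcs in
$\Sigma$, with exactly one arc end on each boundary curve. Its arcs define a
pairing of the terminals. Isotopies may slide an arc end along the boundary,
but not past a marked point.

A vector $\mu\in\Z_{\geq0}^{\CC}$ is \textbf{admissible} if $\mu_C=1$ for the
boundary curves, and the values $\mu_1,\mu_2,\mu_3$ at the cuffs of each pair
of pants have an even sum. We write $|\mu|=\sum_C\mu_C$, and
$\mu\succeq\lambda$ if $\mu_C\geq\lambda_C$ for all $C$. Let $\tau\in\Z^{\CC}$
have $\tau_C\geq0$ whenever $\mu_C=0$. The \textbf{standard multicurve}
$L(\mu,\tau)$ is drawn as follows.
\begin{itemize}
\item If $\mu_1,\mu_2,\mu_3$ satisfy the triangle inequalities, join cuffs $1$
and $2$ by $(\mu_1+\mu_2-\mu_3)/2$ arcs that avoid the tripod, and similarly
for the other two pairs of cuffs.
\item If, say, $\mu_1>\mu_2+\mu_3$, join cuff $1$ to cuffs $2$ and $3$ by
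$\mu_2$ and $\mu_3$ arcs that avoid the tripod. Add $(\mu_1-\mu_2-\mu_3)/2$
arcs from cuff $1$ to itself that go around cuff $2$, each crossing the second
leg once.
\item If $\mu_C>0$, match up the arc ends along $C$ in order, and shift the
strands cyclically by $\tau_C$ positions in a collar of one cuff of $C$. (For a
boundary curve there is only the shift.) For a positive shift, a strand
approaching $C$ runs against the orientation of the cuff.
\item If $\mu_C=0$, add $\tau_C$ parallel copies of $C$.
\end{itemize}
We need only the existence half of the Dehn--Thurston classification
\cite[\S1.2]{PH}.

\begin{theorem}\label{DT}
After its contractible components are deleted, a multicurve $L$ transverse to
$\CC$ is isotopic to some $L(\mu,\tau)$ with $\mu_C\leq|L\cap C|$ for all $C$.
\end{theorem}

When $\mu_C>0$ we write $\tau_C=\rho_C+q_C\mu_C$ with $0\leq\rho_C<\mu_C$, and
when $\mu_C=0$ we put $\rho_C=0$ and $q_C=\tau_C$. Changing $q$ adds or removes
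full turns or closed curves, so \emph{the pairing defined by $L(\mu,\tau)$
depends only on $\mu$ and $\rho$}.

\section{Pants decompositions with few crossings}

In this section we prove Theorem~\ref{list}. We maintain a nonnegative rational
vector $p$ of \textbf{prices} on the edges, which serves as a guess for the
indicator vector of a shortest linkage. The price of a curve is the sum of the
prices of the edges it crosses, counted with multiplicity. We call $p$
\textbf{light} if the prices of the edges at each vertex add up to at most $4$.
In sections~\ref{sec:grow} and~\ref{sec:pants} we either find an inequality
showing that the guess is wrong, or find a pants decomposition of small price.
In section~\ref{sec:list} we use either outcome to improve the guess.

\subsection{Growing a disk}\label{sec:grow}

Let $S^\circ$ be $S$ with the terminals removed. A \textbf{lasso} at a face $f$
is a simple cycle of the dual graph that is not contractible in $S^\circ$,
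together with a dual path from $f$ to that cycle. Put
\[
h=4K+2\,,\qquad m=\lceil\log_2 4N\rceil\,,\qquad R=mh+3\,,\qquad \ell=2R+4\,.
\]

\begin{lemma}\label{grow}
Given a light $p$ and a face $f$, one can find in polynomial time either a
lasso at $f$ of price at most $\ell$, or a set of edges $E'$ such that every
shortest linkage $L$ satisfies
\begin{equation}\label{cut}
w(L\cap E')\leq\sum_{e\in E'}w(e)p(e)-1\,.
\end{equation}
\end{lemma}

\begin{proof}
Measure distances in the dual graph using $p$. Let $U_r$ be the union of the
closed faces at distance at most $r$ from $f$. Since $p$ is light, faces that
share a vertex are at distance at most $2$, so $U_r$ lies in the interior of
$U_{r+2}$.

Let $\Gamma$ be the subgraph of the dual induced by the faces at distance at
most $R$, and take a shortest path tree of $\Gamma$ rooted at $f$. We test each
fundamental cycle for contractibility in $S^\circ$ by cutting along it. A
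non-contractible one gives a lasso of price at most $2R+4$.

Otherwise all closed walks in $\Gamma$ are contractible in $S^\circ$. If $v$ is
a vertex of $U_{R-2}$, the boundary of its dual face lies in $\Gamma$, so $v$
is not a terminal. These dual faces cover $U_{R-2}$, so every loop in $U_{R-2}$
can be pushed into $\Gamma$, and is contractible in $S^\circ$. Each boundary
curve of a thin neighborhood of $U_{R-2}$ therefore bounds a disk with no
terminal. One of these disks contains the neighborhood, since otherwise the
neighborhood and the disks would cover $S$. We regard the interior of that disk
as a plane.

For $0\leq r\leq R-2$, the set $E_r$ of edges in $U_r$ forms a $2$-connected
plane graph, because it is built from triangles glued along edges. Let $O(r)$
be its outer cycle. The disk bounded by $O(r)$ contains $U_r$ and no terminal.
If $r'\geq r+2$, this disk lies in the interior of the disk bounded by $O(r')$.

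An edge $e$ lies on $O(t)$ only if exactly one of its two faces is within
distance $t$ of $f$. This confines $t$ to an interval of length at most $p(e)$.
Hence
\begin{equation}\label{coarea}
\int_0^r w(O(t))\,dt\;\leq\;V(r):=\sum_{e\in E_r}w(e)p(e)\,.
\end{equation}
In particular $V(1)\geq3$, while $V(r)\leq4N$ for all $r$. So there is an
$r\in\{1,1+h,\dots,1+(m-1)h\}$ with $V(r+h)\leq2V(r)$, and we return $E'=E_r$.

To verify \eqref{cut}, consider the $K$ cycles $O(r+2+4j+s)$ for
$0\leq j<K$, where $s\in[0,4]$. They satisfy the hypotheses of
Lemma~\ref{disk}. By \eqref{coarea}, their total weight averaged over $s$ is at
most $V(r+h)/4\leq V(r)/2$. Thus $w(L\cap E_r)\leq V(r)/2\leq V(r)-1$.
\end{proof}

\subsection{From lassos to pants}\label{sec:pants}

\begin{lemma}\label{pants}
Given a light $p$ and a lasso of price at most $\ell$ at every face, one can
find in time $2^{O(\kappa)}N^{O(1)}$ a pants decomposition of total price at
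most $2^{O(\kappa)}\ell$, with $\cross(G)\leq2^{O(\kappa)}N$.
\end{lemma}

\begin{proof}
We start with the boundary curves of $\Sigma$, whose total price is at most
$8k$, and add one curve at a time. Let $\Lambda$ be the current total price,
and let $X$ be a piece of the cut surface that is not a pair of pants. Call a
simple closed curve in $X$ \emph{essential} if it cuts off neither a disk nor a
boundary annulus. We find an essential curve of price $O(\Lambda+\ell)$.
Cutting along essential curves keeps the Euler characteristics of all pieces
negative, so $\pi_1(X)$ is a nonabelian free group.

The components of $X\setminus G$ are simply connected; call them cells, and
choose a point $o$ in each. Starting from $o$, follow the lasso of the face that
contains $o$. If we meet $\partial X$, go once around that boundary curve
instead of continuing. In either case, return to $o$ along the initial path.
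This gives a nontrivial loop $\gamma_o\in\pi_1(X,o)$ of price at most
$2\ell+\Lambda$.

Whenever two cells meet along a segment of an edge, join their points $o,o'$ by
a path $\sigma$ that crosses only this segment. Its price is at most $4$. We
claim that for some such $\sigma$, the loops $\gamma_o$ and
$\sigma\gamma_{o'}\sigma^{-1}$ do not commute. In a free group the centralizer
of a nontrivial element is cyclic, and commuting nontrivial elements have the
same centralizer. So if the claim failed, each $\sigma$ would carry the
centralizer of $\gamma_{o'}$ to that of $\gamma_o$. Every loop in $X$ is
homotopic to a concatenation of paths $\sigma$. The centralizer of $\gamma_o$
would then be a nontrivial cyclic normal subgroup, and a nonabelian free group
has no such subgroup.

The union of $\gamma_o$, $\sigma$, and $\gamma_{o'}$, pushed slightly into the
interior of $X$, is a connected graph of price $O(\Lambda+\ell)$. Take a
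spanning tree of it, together with two further edges whose loops do not commute
in $\pi_1(X)$. A thin neighborhood $Y$ of this subgraph has Euler
characteristic $-1$, so it is a one-holed torus or a pair of pants.

If $Y$ is a one-holed torus, any cycle of the subgraph is nonseparating, and
hence essential. Suppose $Y$ is a pair of pants and none of its boundary curves
is essential. Then each of them cuts off a disk or a boundary annulus. Since
$\pi_1(Y)$ has nonabelian image in $\pi_1(X)$, none of these three regions
contains $Y$, and none of them is a disk. So $X$ is $Y$ with three annuli
attached, which is a pair of pants, a contradiction.

In both cases we get an essential curve that runs along each edge of the
subgraph at most twice. The algorithm finds one by trying all the candidates
and computing Euler characteristics. Each of the $3g-3+2k$ steps multiplies
$\Lambda+\ell$ by at most a constant. Counting crossings in place of prices
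shows the same for $\cross(G)+N$.
\end{proof}

\subsection{The list}\label{sec:list}

\begin{proof}[Proof of Theorem~\ref{list}]
Let $D=2^{O(\kappa)}\log N$ be an integer bound for the price in
Lemma~\ref{pants}, chosen to be at least $\kappa$. Start with $p=0$. In each
round we define an integer vector $a$ on the edges by the first of the
following rules that applies.
\begin{enumerate}
\item If the prices at some vertex add up to more than $4$, let $a$ be $-1$ on
the edges at that vertex and $0$ elsewhere.
\item If Lemma~\ref{grow} returns a set $E'$ for some face, let $a$ be $-w$ on
$E'$ and $0$ elsewhere.
\item Otherwise apply Lemma~\ref{pants}, add its pants decomposition to the
list, and let $a(e)=\cross(e)$. Note that $a\cdot p\leq D$.
\end{enumerate}
There is an integer $B=2^{O(\kappa)}N^2$ such that $\|a\|^2\leq B$ in every
case. We replace $p$ by $p+a/B$ and set its negative entries to zero. We stop
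after $NB+1$ rounds. All prices are multiples of $1/B$, so the running time is
as claimed.

Let $p^*$ be the indicator vector of a shortest linkage, and suppose this
linkage has at least $D+1$ crossings with every listed decomposition. Then
$a\cdot(p^*-p)\geq1$ in every round. For the first rule this holds because a
linkage has degree at most $2$, and for the second it is \eqref{cut}. Therefore
\[
\|p+a/B-p^*\|^2\leq\|p-p^*\|^2-1/B\,.
\]
Setting negative entries to zero does not increase the distance to $p^*$. The
squared distance starts at $\|p^*\|^2\leq N$, so it would become negative, a
contradiction.
\end{proof}

\section{Pfaffian formulas}

Section~\ref{sec:pf} expands a Pfaffian as a sum over systems of paths and
cycles. Section~\ref{sec:conn} chooses a connection adapted to the pants
decomposition. Section~\ref{sec:solve} solves the resulting triangular system,
and section~\ref{sec:main} completes the proof.

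\subsection{The Pfaffian as a sum over configurations}\label{sec:pf}

Let $J=\left[\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right]$ and
$\langle\xi,\xi'\rangle=\xi^TJ\xi'$. Suppose each edge $e=uv$ has a scalar
$x_e$ and a parallel transport $\phi_{uv}=\phi_{vu}^{-1}\in\SL$ from $v$ to
$u$, and each terminal $t$ has a column vector $\xi_t$. For a nonterminal $v$,
let $\xi_v$ be the $2\times2$ identity matrix.

We define a matrix $A$ with one index for each terminal and two for each other
vertex. Orient the edges arbitrarily. An edge $e=uv$ contributes the block
$-x_e\,\xi_u^TJ\phi_{uv}\xi_v$ in position $(u,v)$, and a nonterminal $v$
contributes $\left[\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right]$ in
position $(v,v)$. All other entries are zero.

A \textbf{configuration} is a vertex-disjoint union of $k$ paths that pair up
the terminals in any way, some cycles, and some doubled edges. For a system $L$
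of paths and cycles, put
\[
f(L)=\prod_{\text{paths}}\langle\xi_s,\phi\,\xi_t\rangle
\prod_{\text{cycles}}\tr\phi\,.
\]
Here $\phi$ is the transport around the cycle, or along the path from its end
$t$ to its end $s$, where $s$ precedes $t$ in a fixed order of the terminals.
Doubled edges are ignored in $f$.

\begin{lemma}\label{pf}
We have
\[
\Pf[A-A^T]=\sum_{\text{\rm configurations }L}
\epsilon(L)\,(-1)^{c(L)}f(L)\prod_{e\in L}x_e\,,
\]
where $c(L)$ counts the cycles and doubled edges, a doubled edge appears twice
in the product, and the sign $\epsilon(L)$ depends only on the pairing of the
terminals.
\end{lemma}

\begin{proof}
We use the expansion of $\Pf[A-A^T]$ over directed matchings, as in
\cite[\S3.1]{PW}. In terms of anticommuting variables $\psi_i$, it says that
the Pfaffian is the coefficient of the ordered product of all the variables in
$\exp\sum_{i,j}A_{i,j}\psi_i\psi_j$.

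For a nonterminal $v$ let $\Psi_v=(\psi_v^1,\psi_v^2)^T$, and for a terminal
let $\Psi_t=\psi_t\xi_t$. The exponential is
\[
\prod_{v\text{ nonterminal}}(1+\psi_v^1\psi_v^2)
\prod_{e}\Big(1+\omega_e+\tfrac12\omega_e^2\Big)\,,
\qquad
\omega_e=-x_e\Psi_u^TJ\phi_{uv}\Psi_v\,.
\]
Since $\phi^TJ\phi=J$, the even element $\omega_e$ does not depend on the
orientation of $e$. In a term that contains every variable, each terminal meets
one chosen edge, and each other vertex meets zero or two, counted with
multiplicity. These terms correspond to configurations.

At a nonterminal we have $\Psi_v\Psi_v^T=J\psi_v^1\psi_v^2$. With $J^2=-1$,
this gives
\begin{align*}
(-\Psi_u^TJ\phi\Psi_v)(-\Psi_v^TJ\phi'\Psi_{u'})
&=(-\Psi_u^TJ\phi\phi'\Psi_{u'})\,\psi_v^1\psi_v^2\,,\\
-\Psi_v^TJ\phi\Psi_v&=-(\tr\phi)\,\psi_v^1\psi_v^2\,.
\end{align*}
Thus, apart from the $x_e$'s and the even factors $\psi_v^1\psi_v^2$, a path
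contributes $-\langle\xi_s,\phi\xi_t\rangle\psi_s\psi_t$, a cycle contributes
$-\tr\phi$, and a doubled edge contributes $-1$. Sorting the terminal variables
gives a sign that depends only on the pairing.
\end{proof}

\subsection{A connection adapted to the pants}\label{sec:conn}

Give each curve $C\in\CC$ two indeterminates $z_C$ and $b_C$. The transport
along a path will be the product of matrices attached to its crossings with the
tripods and with $\CC$.

In each pair of pants, number the cuffs so that a small counterclockwise loop
around the center of the tripod crosses the legs in the order $3,2,1$. Let
$z_1,z_2,z_3$ be the variables of the cuffs (two of which may coincide).
Crossing leg $i$ counterclockwise, which is the direction of cuff $i$, applies
the matrix $M_i$, where
\[
M_1=\begin{bmatrix}z_1&1/z_1-z_3/z_2\\0&1/z_1\end{bmatrix},\qquad
M_2=\begin{bmatrix}1/z_2&0\\z_1/z_3-z_2&z_2\end{bmatrix},\qquad
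M_3=(M_1M_2)^{-1}\,.
\]
The vectors $\eta_1=(1,0)^T$, $\eta_2=(0,1)^T$, $\eta_3=(1,1)^T$ satisfy
$M_i\eta_i=z_i\eta_i$. Let $\eta_i'$ be the eigenvector of $M_i$ with
eigenvalue $1/z_i$ and $\langle\eta_i,\eta'_i\rangle=1$. If $\zeta$ is an
integer vector with $\langle\eta_i,\zeta\rangle=1$, then
\begin{equation}\label{eta}
\eta_i'=\frac{(M_i-z_i)\zeta}{z_i^{-1}-z_i}\,.
\end{equation}

Suppose the two cuffs of a non-boundary curve $C$ have the data $M,\eta,\eta'$
and $\tilde M,\tilde\eta,\tilde\eta'$. Crossing $C$ from the first to the
second applies the matrix $T_C$ given by
\begin{equation}\label{glue}
T_C\,\xi=b_C\langle\eta,\xi\rangle\,\tilde\eta
+b_C^{-1}\langle\eta',\xi\rangle\,\tilde\eta'\,.
\end{equation}
It sends $\eta'$ to $b_C\tilde\eta$ and $\eta$ to $-b_C^{-1}\tilde\eta'$. So it
lies in $\SL$, its inverse has the same form up to sign, and
$\tilde MT_CM=T_C$. If $C$ is the boundary curve around a terminal $t$, we stop
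the edges of $t$ at $C$, and set $\xi_t=b_C\eta$.

The identities $M_1M_2M_3=1$ and $\tilde MT_CM=T_C$ say that the transport is
trivial around the tripod centers and the interior marked points. So the
connection is flat. Thus $f(L)$ is defined for every multicurve and is
invariant under isotopy, and a contractible component contributes a factor of
$2$.

For admissible $\lambda$ and $\mu$, let $f_{\mu,\rho}^\lambda(z)$ be the
coefficient of $b^\lambda$ in $f(L(\mu,\rho))$. Put
$\delta=\prod_C(z_C-z_C^{-1})^2$.

\begin{lemma}\label{weights}
Suppose $|\lambda|,|\mu|\leq D$, and write $\tau$ in terms of $\rho$ and $q$ as
after Theorem~\ref{DT}.
\begin{enumerate}
\item[\rm(i)] $\delta^Df_{\mu,\rho}^\lambda$ is a Laurent polynomial in $z$,
and it is zero unless $\mu\succeq\lambda$.
\item[\rm(ii)] The coefficient of $b^\lambda$ in $f(L(\mu,\tau))$ is
\[
f_{\mu,\rho}^\lambda(z)\prod_{C:\,\mu_C>0}z_C^{\lambda_Cq_C}
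\prod_{C:\,\mu_C=0}(z_C+z_C^{-1})^{q_C}\,.
\]
\item[\rm(iii)] $\delta^Df_{\lambda,\rho}^\lambda=\pm z^\rho c_\lambda(z)$,
where $c_\lambda$ is a nonzero Laurent polynomial that does not depend on
$\rho$. There is a bound $d=O(\kappa D)$, independent of $\lambda$, on its
order of vanishing at any point with nonzero coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eta} and \eqref{glue}, since $L(\mu,\rho)$ meets
$C$ exactly $\mu_C$ times.

For (ii), suppose first that $\mu_C>0$. Increasing $q_C$ by one gives every
strand one more full turn before it reaches $C$. This replaces $T_C$ by
$T_CM^{-1}$, which is the same as replacing $b_C$ by $z_Cb_C$. The same is true
if the collar lies on the other side of $C$. For a boundary curve the turn
replaces $\xi_t$ by $M\xi_t=z_C\xi_t$, again with the same effect. If
$\mu_C=0$, each parallel copy of $C$ contributes $\tr M=z_C+z_C^{-1}$.

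For (iii), the coefficient of $b^\lambda$ in $f(L(\lambda,\rho))$ is obtained
by keeping only the first term of \eqref{glue} at each crossing. Up to sign,
this cuts all the strands at $\CC$, and attaches to each end the vector $\eta$
of its cuff. In the collar of $C$ the strands cross the tripod leg $\rho_C$
times in total, which contributes $z_C^{\rho_C}$. What remains is a product
over the arcs in the pairs of pants, and it does not depend on $\rho$.

An arc between different cuffs contributes
$\pm\langle\eta_i,\eta_j\rangle=\pm1$. An arc from cuff $i$ around cuff $j$
contributes $\pm\langle\eta_i,M_j\eta_i\rangle$. If this were zero, $\eta_i$
would be a common eigenvector of $M_1,M_2,M_3$. Then some product
$z_1^{\pm1}z_2^{\pm1}z_3^{\pm1}$ would equal $1$, which is impossible because
its total degree is odd. Including $\delta^D$, we see that $c_\lambda$ is a
product of $O(\kappa D)$ nonzero Laurent polynomials, each of bounded degree in
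at most three variables.
\end{proof}

\subsection{Solving for the pairings}\label{sec:solve}

Set $x_e=x^{w(e)}y^{\cross(e)}$, and let $F$ be the sum of the coefficients of
$y^0,\dots,y^D$ in $\Pf[A-A^T]$. The paths and cycles of a configuration form a
multicurve. For each configuration that contributes to $F$, fix one standard
form given by Theorem~\ref{DT}. Collecting terms in Lemma~\ref{pf} gives
\[
F=\sum_{|\mu|\leq D}\sum_\tau a_{\mu,\tau}(x)\,f(L(\mu,\tau))\,.
\]
Here a configuration $L$ with $j$ contractible cycles contributes
$\epsilon(L)(-1)^{c(L)}2^jx^{w(L)}$ to the coefficient $a_{\mu,\tau}$ of its
standard form. We do not compute these coefficients. We group them into Laurent
polynomials in new variables $u_C$:
\[
P_{\mu,\rho}(u)=\sum_q a_{\mu,\tau}(x)\prod_{C:\,\mu_C>0}u_C^{q_C}
\prod_{C:\,\mu_C=0}(u_C+u_C^{-1})^{q_C}\,.
\]

\begin{lemma}\label{lowest}
Let $Z(x)$ be the sum of $P_{\mu,\rho}(1,\dots,1)$ over those $(\mu,\rho)$ for
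which $L(\mu,\rho)$ joins $s_i$ to $t_i$ for all $i$. If no linkage has
$\cross(L)\leq D$, then $Z=0$. Otherwise the lowest exponent in $Z$ is the
minimum weight of such a linkage.
\end{lemma}

\begin{proof}
The polynomial $Z$ is a sum over the configurations that have the required
pairing and at most $D$ crossings. Removing the cycles and doubled edges from
such a configuration leaves a linkage with at most $D$ crossings. This linkage
is strictly lighter if anything was removed. So the terms of lowest degree come
from linkages alone, and they all have the same coefficient $\epsilon=\pm1$.
\end{proof}

Let $F_\lambda$ be the coefficient of $b^\lambda$ in $\delta^DF$. For
$\mu\succeq\lambda$, let $z^{\mu,\lambda}$ be the vector whose entry at $C$ is
$z_C^{\lambda_C}$ if $\mu_C>0$, and is $z_C$ if $\mu_C=0$. For admissible
$\lambda$ with $|\lambda|\leq D$, Lemma~\ref{weights} gives the triangular
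system
\begin{equation}\label{system}
c_\lambda(z)\sum_\rho\pm z^\rho P_{\lambda,\rho}(z^{\lambda,\lambda})
=F_\lambda-\sum_{\substack{\mu\succeq\lambda,\ \mu\neq\lambda\\|\mu|\leq D}}
\sum_\rho\delta^Df_{\mu,\rho}^\lambda(z)\,P_{\mu,\rho}(z^{\mu,\lambda})\,.
\end{equation}
We want to evaluate it at roots of unity, where $c_\lambda$ may vanish, so we
keep some derivatives. Define ideals
\[
I=(u_C-1:C\in\CC)\subset\Q[u^{\pm1}]\,,\qquad
I_\lambda=\big(z_C^{\max(\lambda_C,1)}-1:C\in\CC\big)\subset\Q[z^{\pm1}]\,.
\]
The ideal $I_\lambda$ has finitely many complex zeros, all of them simple. So
$I_\lambda^j$ consists of the Laurent polynomials that vanish to order at least
$j$ at each of these points. A linkage has weight at most $N$, so we work
modulo $x^{N+1}$, and in \eqref{system} we treat each power of $x$ separately.
Put $j_\lambda=1+d|\lambda|$.

\begin{lemma}\label{jets}
The residue of $F_\lambda$ modulo $I_\lambda^{j_\lambda+d}$ can be computed in
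time $D^{O(\kappa)}(N+\cross(G))^{O(1)}$.
\end{lemma}

\begin{proof}
Replace $y$ by $\delta y$. By \eqref{eta} and \eqref{glue}, the entries of $A$
then lie in $\Z[x,y,b^{\pm1},z^{\pm1}]$, and each of their monomials has its
$b$-exponents bounded in absolute value by its $y$-exponent. We work in the
subring spanned by such monomials, modulo $x^{N+1}$, $y^{D+1}$, and
$I_\lambda^{j_\lambda+d}$. For the $z$-variables a basis is given by the
products
\[
z^\rho\prod_C\big(z_C^{\max(\lambda_C,1)}-1\big)^{i_C}\,,\qquad
0\leq\rho_C<\max(\lambda_C,1)\,,\quad \sum_Ci_C<j_\lambda+d\,.
\]
There are $O(\kappa)$ curves, and $j_\lambda+d=D^{O(1)}$ because
$D\geq\kappa$. So the quotient ring has rank at most $(N+1)D^{O(\kappa)}$.

A Pfaffian can be computed without division, by an algebraic branching program
of polynomial size \cite{MSV}. We run it in this quotient ring. Each
intermediate value is the residue of a Laurent polynomial whose degree and
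coefficient lengths are polynomially bounded, so its coordinates have
polynomial length. Finally we multiply the coefficient of $y^i$ by
$\delta^{D-i}$, sum over $i\leq D$, and take the coefficient of $b^\lambda$.
\end{proof}

\begin{lemma}\label{solve}
The residues of all the $P_{\lambda,\rho}$ modulo $I^{j_\lambda}$ can be
computed in time $D^{O(\kappa)}(N+\cross(G))^{O(1)}$.
\end{lemma}

\begin{proof}
There are $D^{O(\kappa)}$ pairs $(\mu,\rho)$. The multicurve $L(\mu,\rho)$ has
$O(D)$ crossings with $\CC$ and the tripods, so we can expand
$\delta^Df(L(\mu,\rho))$ in time $D^{O(\kappa)}$. This gives all the
coefficients and signs in \eqref{system}.

We treat the vectors $\lambda$ in decreasing order of $|\lambda|$. Each $\mu$
on the right-hand side of \eqref{system} has $j_\mu\geq j_\lambda+d$. The
substitution $u=z^{\mu,\lambda}$ maps $I$ into $I_\lambda$. Indeed, it sends
$u_C-1$ to $z_C^{\lambda_C}-1$ if $\lambda_C>0$, to $0$ if
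$\lambda_C=0<\mu_C$, and to $z_C-1$ if $\lambda_C=\mu_C=0$. By induction and
Lemma~\ref{jets}, we therefore know the right-hand side modulo
$I_\lambda^{j_\lambda+d}$.

Orders of vanishing add under multiplication. So by Lemma~\ref{weights}(iii),
$c_\lambda Q\in I_\lambda^{j_\lambda+d}$ implies $Q\in I_\lambda^{j_\lambda}$.
Solving a rational linear system of size $D^{O(\kappa)}$ thus determines
\[
\sum_\rho\pm z^\rho P_{\lambda,\rho}(z^{\lambda,\lambda})
\pmod{I_\lambda^{j_\lambda}}\,.
\]
Under the substitution $u=z^{\lambda,\lambda}$, the ring $\Q[z^{\pm1}]$ is a
free $\Q[u^{\pm1}]$-module with basis $\{z^\rho\}$, and $I$ generates
$I_\lambda$. So we can read off each $P_{\lambda,\rho}$ modulo $I^{j_\lambda}$.

The residues passed on to later steps are the true residues of the
$P_{\lambda,\rho}$. These Laurent polynomials have polynomially bounded degrees
and coefficient lengths, so the lengths of the numbers do not accumulate.
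\end{proof}

\begin{proof}[Proof of Theorem~\ref{extract}]
Since $j_\mu\geq1$, Lemma~\ref{solve} gives every $P_{\mu,\rho}(1,\dots,1)$. We
find the pairing of each $L(\mu,\rho)$ by following its arcs, and
Lemma~\ref{lowest} then gives the minimum weight. To find a linkage, go through
the edges one at a time, and set $x_e=0$ whenever doing so leaves this minimum
unchanged. The edges that remain form a linkage of the required kind.
\end{proof}

\subsection{Proof of main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{extract} to each pants decomposition listed by
Theorem~\ref{list}, and return the lightest linkage found. If a linkage exists,
some shortest linkage has at most $D$ crossings with a listed decomposition, so
the answer is correct. The running time is
\[
\big(2^{O(\kappa)}\log N\big)^{O(\kappa)}N^{O(1)}\,.
\]
Since $2\kappa\log\log N\leq\kappa^2+(\log\log N)^2$, we have
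$(\log N)^{O(\kappa)}\leq2^{O(\kappa^2)}N^{o(1)}$. With
$N=(\kappa nW)^{O(1)}$, this gives the stated bound.
\end{proof}

\section{Open problems}

The exact algorithm is polynomial in the weights rather than in their lengths.
Is the problem fixed-parameter tractable for weights written in binary? The
weights enter both through the degree in $x$ and through the factor $\log N$ in
the number of crossings.

Lemma~\ref{pf} needs each edge to have the same weight in both directions, and
the gluing \eqref{glue} uses the orientation of the surface. What happens for
directed planar graphs, and for nonorientable surfaces?

We solved the system \eqref{system} by elimination. In the annular setting of
\cite{KW,PW}, the analogous inverse is described by cover-inclusive Dyck
tilings. Is there a similar description here?

\end{document}
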